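\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ep}{\varepsilon}
\newcommand{\BB}{\mathbb}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\ol}{\overline}
\newcommand{\mcl}{\mathcal}
\newcommand{\kk}{\mathsf k}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\dist}{\operatorname{dist}}

\title{The Liouville first passage percolation exponent for small and large $\xi$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\lambda(\xi)$ be the distance exponent of Liouville first passage percolation with parameter $\xi$. We prove that for small $\xi$ it is bounded above and below by constant multiples of $\xi^{4/3}$. Equivalently, the Hausdorff dimension of $\gamma$-Liouville quantum gravity satisfies $d_\gamma-2\asymp\gamma^{4/3}$. Earlier upper bounds were linear, and the earlier lower bound of Ding and Goswami lost a logarithm. It follows that the formula $d_\gamma=2+\gamma^2/2+\gamma/\sqrt6$ suggested by Ding and Gwynne is false for all small $\gamma$.

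We also prove that $\lambda(\xi)\ge 1-C/\xi$. The best previous lower bound for large $\xi$ was $0$. Hence $\lambda(\xi)\to1$ as $\xi\to\infty$, and the background charge satisfies $Q(\xi)=O(\xi^{-2})$.
\end{abstract}

\section{Introduction}\label{sec-intro}

For $\gamma\in(0,2)$, \emph{$\gamma$-Liouville quantum gravity (LQG)} is the random geometry with formal area element $e^{\gamma h}\,dz$, where $h$ is a planar Gaussian free field (GFF). Its metric was constructed in~\cite{dddf,gm} as the limit of \emph{Liouville first passage percolation (LFPP)}, in which length is weighted by the exponential of $\xi$ times a regularization of $h$. The parameters are related by $\xi=\gamma/d_\gamma$, where $d_\gamma$ is the Hausdorff dimension of the metric~\cite{dg,gp-kpz}. Larger values of $\xi$ give the critical and supercritical LQG metrics~\cite{dg-unique}.

The only known value of the dimension is $d_{\sqrt{8/3}}=4$. Ding and Goswami~\cite{dgo} showed that the prediction of Watabiki~\cite{wat} fails for small $\gamma$. Ding and Gwynne~\cite{dg} then put forward the alternative
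\begin{equation}\label{eqn-dg}
d_\gamma^{\mathrm{DG}}=2+\frac{\gamma^2}{2}+\frac{\gamma}{\sqrt6}.
\end{equation}
Its continuation to large $\xi$ was ruled out in~\cite{dgs}. For $\gamma\in(0,2)$, however, it has been compatible with all rigorous bounds, and it fits the most reliable simulations well~\cite{bb}.

In this paper we improve the bounds of Gwynne and Pfeffer~\cite{gp} for the LFPP exponent, and their later refinements, at both ends of the parameter range. For small $\xi$ we find the exponent up to a constant factor, which disproves~\eqref{eqn-dg}. For large $\xi$ we find its limit and bound the rate of convergence.

\subsection*{Definition of the model}

We use the setting of~\cite{gp}. Let $h$ be a whole-plane GFF with mean zero on the unit circle, and let $h_\ep(z)$ be its mean on $\partial B_\ep(z)$. Put $\BB S=[0,1]^2$ and $\BB S^\ep=\BB S\cap\ep\BB Z^2$. A \emph{crossing} is a nearest-neighbor path $P$ in $\BB S^\ep$ from the leftmost column to the rightmost column. Define
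\[
L_h^{\xi,\ep}(P)=\sum_j \ep\, e^{\xi h_\ep(P(j))},\qquad D^{\xi,\ep}=\min_{\text{crossings }P}L_h^{\xi,\ep}(P).
\]
``With high probability'' means with probability tending to $1$ as $\ep\to0$ with $\xi$ fixed. The distance exponent is
\[
\lambda(\xi)=\sup\{\alpha : D^{\xi,\ep}\le\ep^\alpha\text{ with high probability}\}.
\]
By~\cite[Theorem 1.5]{dg}, in the form recorded in~\cite[Section 1]{gp},
\begin{equation}\label{eqn-lambda-d}
\lambda(\gamma/d_\gamma)=1-\frac{2+\gamma^2/2}{d_\gamma},\qquad\gamma\in(0,2).
\end{equation}
Throughout, $c$ and $C$ are positive universal constants which may change from line to line.

We recall what is known about $\lambda$. Gwynne and Pfeffer~\cite[Theorem 2.3]{gp}, building on~\cite{dg}, proved that
\[
\max\{-\xi^2/2,-1/2\}\le\lambda(\xi)\le\min\{\sqrt2\,\xi,1\},
\]
and that $\lambda(\xi)$ lies between $\frac14-\frac{\xi^2}2$ and $\frac16+\big(\sqrt{5/2}-\frac1{\sqrt6}\big)\big(\xi-\frac1{\sqrt6}\big)$. Cardoso-Perell\'o and Contreras-Hip~\cite{cc} recently improved this last affine bound by a non-explicit amount in the subcritical phase. Ang~\cite{ang} showed that $\lambda\ge0$, and Ding, Gwynne and Sep\'ulveda~\cite{dgs} showed that $\lambda<1$.\footnote{Some of these papers use other regularizations of the field, or crossings of other shapes. We quote them only for comparison.} Together with~\cite{dgo}, these works give the following, which are the best quantitative bounds we know of in the two extreme regimes:
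\begin{align}
c\,\xi^{4/3}/\log(1/\xi)\le\lambda(\xi)&\le\sqrt2\,\xi &&\text{for small }\xi,\label{eqn-old-small}\\
0\le\lambda(\xi)&\le1-ce^{-C\xi}&&\text{for large }\xi.\label{eqn-old-large}
\end{align}

\section{Main results}\label{sec-results}

Our first theorem improves both sides of~\eqref{eqn-old-small} so that they match.

\begin{thm}[Small $\xi$]\label{thm-small}
There are universal constants $\xi_0,c,C>0$ such that for each $\xi\in(0,\xi_0]$, with high probability
\[
\ep^{C\xi^{4/3}}\le D^{\xi,\ep}\le\ep^{c\xi^{4/3}}.
\]
In particular, $c\,\xi^{4/3}\le\lambda(\xi)\le C\xi^{4/3}$.
\end{thm}

Our second theorem improves the lower bound in~\eqref{eqn-old-large}.

\begin{thm}[Large $\xi$]\label{thm-large}
There is a universal constant $C$ such that $\lambda(\xi)\ge1-C/\xi$ for all $\xi>0$. In particular, $\lim_{\xi\to\infty}\lambda(\xi)=1$.
\end{thm}

\begin{cor}[Order of $d_\gamma-2$]\label{cor-d}
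There are universal constants $c,C>0$ such that
\[
2+c\,\gamma^{4/3}\le d_\gamma\le2+C\gamma^{4/3},\qquad\forall\gamma\in(0,2).
\]
Consequently $d_\gamma<d_\gamma^{\mathrm{DG}}$ for all sufficiently small $\gamma$.
\end{cor}
\begin{proof}
By~\eqref{eqn-lambda-d}, $d_\gamma-2=\gamma^2/2+d_\gamma\lambda(\gamma/d_\gamma)$. The function $\gamma\mapsto d_\gamma$ is increasing with values in $(2,5)$~\cite{dg}. So Theorem~\ref{thm-small} gives the bounds for small $\gamma$, and they extend to all $\gamma$ after changing the constants. The last assertion holds because $\gamma^{4/3}=o(\gamma)$.
\end{proof}

Barkley and Budd~\cite{bb} measured values below~\eqref{eqn-dg} for small $\gamma$, where their simulations were less accurate. Corollary~\ref{cor-d} shows that there is a true deviation of this sign.

\begin{remark}
We have not optimized the constants, and we claim no numerical improvement at particular values such as $\gamma=\sqrt2$. We also do not know whether the rate $1/\xi$ in Theorem~\ref{thm-large} is sharp.
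\end{remark}

\subsection*{Ideas of the proofs}

Bending a path by an angle $\theta$ at one scale costs a fraction $\theta^2$ of its length, and can lower the average of the field along it by about $\sqrt\theta$. The maximum of $\xi\sqrt\theta-\theta^2$ has order $\xi^{4/3}$. This balance underlies~\cite{dgo}. It also appears in the grid matching theorem of Leighton and Shor~\cite{ls,tal} and in the work of Ding and Wirth~\cite{dw} on the random field Ising model.

Our short crossing is built by repeatedly erecting thin triangles, as in~\cite{dw}. Each choice depends on a single Gaussian variable, which lets us estimate the expected length with no logarithmic loss. To bound \emph{all} crossings from below, we group the scales into blocks of about $\xi^{-2/3}$ dyadic scales. A block is short enough for the exponential to be linearized, so that a chaining argument of Leighton--Shor type applies. It is also long enough for a union bound over all locations to cost only a constant factor in the exponent. The blocks are combined using a tree of subpaths, a device used for LFPP in~\cite{dz}.

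For Theorem~\ref{thm-large}, we trap a path between level lines of the GFF, drawn alternately from above and below, with heights decreasing in steps of order $\delta$. We show that the number of vertices used at step $k$ is at most about $\Lambda^k\ep^{-10\delta}$, where $\Lambda$ does not depend on $\delta$. We then take $\delta$ of order $1/\xi$. Iterated level lines are a standard tool (see, e.g.,~\cite{as}), and exploration martingales were combined with harmonic measure to find short paths by Ding and Li~\cite{dl}. We also use an exact formula of Ang, Holden and Sun~\cite{ahs}.

\section{Proof of Theorem~\ref{thm-small}}\label{sec-small}

\subsection{White noise decomposition}

Fix a smooth radial function $\kk\ge0$ supported in $B_1(0)$ with $\int\kk^2=1$. Let $W$ be a white noise on $\BB C\times(0,\infty)$. For $0<a<b$ set
\[
\phi_{a,b}(z)=\int_a^b\int_{\BB C}\kk\Big(\frac{z-y}{t}\Big)t^{-3/2}\,W(dy,dt).
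\]
This is a smooth centered Gaussian field with variance $\log(b/a)$, and its law is invariant under isometries. Fields with disjoint intervals of scales are independent, and $\phi_{ra,rb}(r\,\cdot)$ has the law of $\phi_{a,b}$. Derivatives of order $j\ge1$ have variance at most $C_ja^{-2j}$. Hence the Sobolev inequality and Gaussian concentration give
\begin{equation}\label{eqn-grad}
\BB P\Big[\sup_{B_a(z)}a|\nabla\phi_{a,b}|>u\Big]\le Ce^{-cu^2},\qquad u>0.
\end{equation}

\begin{lem}\label{lem-couple}
We can couple $h$ and $W$ so that the following holds. Fix $b>0$ and $A\ge1$, and let $a=a(\ep)\in[\ep/A,A\ep]$ be deterministic. With high probability,
\[
|h_\ep(z)-\phi_{a,b}(w)|\le(\log\ep^{-1})^{2/3},\qquad\forall z\in\BB S^\ep,\ w\in B_{A\ep}(z).
\]
\end{lem}
\begin{proof}
As $R\to\infty$ we have $\int_0^R(\kk*\kk)(x/t)\,dt/t=\log(R/|x|)+\mathrm{const}+o(1)$. So $\phi_{0,\infty}$, tested against measures of total mass zero, is a whole-plane GFF modulo constants. Let $h$ be this field, normalized on the unit circle.

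Consider the contribution of scale $t$ to a variance, per unit of $dt/t$. For the mean over a circle of radius $r\ge t$ it is $O(t/r)$, since $\kk$ has compact support. For the difference of two means over subsets of a set of diameter $r\le t$ it is $O(r^2/t^2)$, since $\kk$ is smooth. For $h_\ep(z)-\phi_{a,b}(z)$ it is therefore $O(\min\{t/\ep,\ep/t\}+\min\{t,1/t\})$, with constants depending on $A$ and $b$. Thus this difference has bounded variance, uniformly in $\ep$ and $z\in\BB S$. The lemma follows from~\eqref{eqn-grad} and a union bound over $\BB S^\ep$.
\end{proof}

\subsection{The upper bound for distances}

Let $\xi\le1$, and let $\theta\in(0,1/4]$ be chosen later. Put
\[
v=\log\frac{24}{\sqrt{1+\theta^2}}\in[3,4],\qquad r_k=e^{-vk},\qquad t_k=\frac{\theta r_k}{24},\qquad\phi^k=\phi_{t_{k+1},t_k}.
\]
We construct polygonal curves $\Pi_k$ consisting of $24^k$ segments of length $r_k$, starting from $\Pi_0=[i/2,1+i/2]$.

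Given a segment $I$ of $\Pi_k$, use Euclidean coordinates in which $I=[0,r_k]\times\{0\}$. Let $R_I^+=[0,r_k]\times[0,\theta r_k]$, let $R_I^-$ be its reflection in $I$, and set
\[
Z_I=(2\theta r_k^2v)^{-1/2}\int_{t_{k+1}}^{t_k}\int_{\BB C}\big(\mathbf 1_{R_I^+}-\mathbf 1_{R_I^-}\big)(y)\,t^{-1/2}\,W(dy,dt).
\]
Choose $\sigma\in\{\pm1\}$ so that $\sigma Z_I<0$. Replace $I$ by the two-segment path with the same endpoints through $(r_k/2,\sigma\theta r_k/2)$. Cut this path into $24$ equal segments, the \emph{children} of $I$. Doing this for every $I$ gives $\Pi_{k+1}$. Note that $\Pi_k$ depends only on the noise at scales above $t_k$.

Each point of a child of $I$ is within $\theta r_k/2$ of $I$. So all descendants of $I$ lie within $\theta r_k$ of $I$. Call a child \emph{central} if it is not among the first three or the last three. A central child is at distance at least $3t_k$ from the complement of $R_I^\sigma$, and its descendants lie within $\theta r_{k+1}\le2t_k$ of it. Therefore
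\begin{equation}\label{eqn-central}
B_{t_k}(z)\subset R_I^\sigma\quad\text{if $z$ lies on a central child of $I$ or on a descendant of one.}
\end{equation}
For deterministic $I$ and $z$, the variable $Z_I$ is a standard Gaussian and
\[
|\Cov(\phi^k(z),Z_I)|\le\beta:=(2\theta r_k^2v)^{-1/2}(t_k-t_{k+1})\int\kk .
\]
If $B_{t_k}(z)\subset R_I^\sigma$, the covariance equals $\sigma\beta$. The number $\beta$ does not depend on $k$ and is comparable to $\sqrt\theta$. So, for a standard Gaussian $Z$ and a universal $c_1>0$,
\[
p:=\BB P[0<Z<\xi\beta]\ge c_1\xi\sqrt\theta.
\]

Fix $J\geq 1$. A point $z$ of $\Pi_J$ is specified by an address in $\{1,\dots,24\}^J$ and a relative position in the last segment. Fix both, and also fix signs $\sigma_0,\dots,\sigma_{J-1}$. These data determine deterministic ancestors $I_0,\dots,I_{J-1}$ and a deterministic point $z$. The construction uses these signs along this address exactly when $\sigma_kZ_{I_k}<0$ for all $k$. By independence of the scales and the Gaussian shift formula,
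\[
\BB E\Big[\prod_{k<J}e^{\xi\phi^k(z)}\mathbf 1_{\{\sigma_kZ_{I_k}<0\}}\Big]
=\prod_{k<J}e^{\xi^2v/2}\,\BB P\big[Z+\xi\sigma_k\Cov(\phi^k(z),Z_{I_k})<0\big].
\]
By~\eqref{eqn-central}, the $k$th probability is $\frac12-p$ if the address selects one of the $18$ central children of $I_k$. Otherwise it is at most $\frac12+p$. Summing over signs and addresses gives
\begin{align*}
\BB E\int_{\Pi_J}e^{\xi\phi_{t_J,t_0}}|dz|
&\le r_J\Big(e^{\xi^2v/2}\big[18(1-2p)+6(1+2p)\big]\Big)^J\\
&=\Big(\sqrt{1+\theta^2}\,e^{\xi^2v/2}(1-p)\Big)^J
\le\exp\Big(J\big[\tfrac12\theta^2+2\xi^2-c_1\xi\sqrt\theta\big]\Big).
\end{align*}
Take $\theta=(c_1\xi)^{2/3}$. For small $\xi$ the right side is at most $\exp(-\frac14(c_1\xi)^{4/3}J)$.

Now choose $J$ with $\ep\le r_J<24\ep$, so that $J\ge\frac14\log\ep^{-1}-1$. The curve $\Pi_J$ stays within $1/4$ of $\Pi_0$, so it has a subcurve which crosses $\BB S$ from left to right. Hence there is a simple crossing $P$ whose vertices are within $3\ep$ of $\Pi_J$. Each segment of $\Pi_J$ is that close to a bounded number of vertices. By Lemma~\ref{lem-couple}, with high probability
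\[
L_h^{\xi,\ep}(P)\le\ep^{-o(1)}\int_{\Pi_J}e^{\xi\phi_{t_J,t_0}}|dz|.
\]
Markov's inequality now gives $D^{\xi,\ep}\le\ep^{c\xi^{4/3}}$ with high probability. \qed

\subsection{One block of scales}

Let $m\ge1$ be an integer, $K=2^m$ and $\phi=\phi_{1/K,1}$. A \emph{chain} is a sequence $x_0,\dots,x_N\in B_4(0)$ such that
\[
|x_{i+1}-x_i|=1/K\ \text{ for all }i,\qquad 1-1/K<|x_N-x_0|\le1.
\]
These conditions force $N\ge K$. The \emph{weight} of the chain is
\[
\frac1K\sum_{i=0}^{N-1}\exp\Big(\xi\inf_{B_{1/K}(x_i)}\phi\Big).
\]

\begin{prop}\label{prop-block}
There is a universal $c_0>0$ with the following property. For each $m$ there is a random variable $T\ge1$, determined by $\phi$, such that $\BB E e^{mT}\le e^{2m}$ and such that for $0<\xi\le c_0m^{-3/2}$ every chain has weight at least $e^{-32T/m}$.
\end{prop}

\begin{proof}
\emph{Step 1: integrals along graphs.} A \emph{frame} is a pair $(a,\omega)$ with $a\in K^{-1}\BB Z^2\cap B_5(0)$ and $\omega^K=1$. There are at most $CK^3$ frames. Given a frame and a bounded measurable $f:[0,1]\to\BB R$, put
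\[
S(f)=\int_0^1\phi\big(a+\omega(x+if(x))\big)\,dx.
\]
We claim that
\begin{equation}\label{eqn-var}
\Var S(0)\le C,\qquad\Var(S(f)-S(g))\le C\|f-g\|_{L^1}.
\end{equation}
We may assume that $a=0$ and $\omega=1$. The second variance equals
\[
\int_{1/K}^1t^{-3}\int_{\BB C}\bigg(\int_0^1\Big[\kk\Big(\frac{x+if(x)-y}t\Big)-\kk\Big(\frac{x+ig(x)-y}t\Big)\Big]dx\bigg)^2dy\,dt.
\]
The innermost integrand vanishes unless $|x-\operatorname{Re}y|\le t$. Applying Cauchy--Schwarz in $x$ and then integrating in $y$, we get the bound
\[
C\int_0^1\int_0^\infty\min\{1,|f(x)-g(x)|^2/t^2\}\,dt\,dx=2C\|f-g\|_{L^1}.
\]
The same computation gives $\Var S(0)\le2$.

\medskip\noindent
\emph{Step 2: definition of $T$.} Call a sequence of continuous functions $g_0=0,g_1,\dots,g_k$ on $[0,1]$ \emph{admissible} if each $g_j$ vanishes at $0$ and $1$, takes values in $m^{-1}2^{-j}\BB Z$ at the points of $2^{-j}\BB Z$, and is affine between these points. Such a sequence is determined by the integers
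\[
n_j(l)=m2^j(g_j-g_{j-1})(l2^{-j}),\qquad1\le j\le k,\quad0<l<2^j.
\]
Put $w_j=2^j+\sum_l|n_j(l)|$. For a large universal constant $C_1$ and $t\ge1$, consider the following conditions.
\begin{enumerate}
\item[(a)] On $B_{20}(0)$ we have $|\phi|\le C_1m\sqrt t$ and $|\nabla\phi|\le C_1K\sqrt{mt}$.
\item[(b)] In every frame, $|S(0)|\le C_1\sqrt{mt}$.
\item[(c)] In every frame, for every $1\le k\le m$ and every admissible $g_0,\dots,g_k$,
\[
|S(g_k)-S(g_{k-1})|\le C_1m^{-1/2}2^{-k}(w_1+\dots+w_k+mt).
\]
\end{enumerate}
By~\eqref{eqn-grad}, \eqref{eqn-var} and $\Var\phi(z)=m\log2$, the probability that (a) or (b) fails is at most $CK^3e^{-cC_1^2mt}$.

For (c), note that $\|g_k-g_{k-1}\|_{L^1}\le4^{-k}w_k/m$. By~\eqref{eqn-var}, a given inequality in (c) fails with probability at most $2e^{-A(w_1+\dots+w_k+mt)}$, where $A=cC_1^2$. If $A$ is large, then
\[
\sum_{n_j}e^{-Aw_j}\le\Big(e^{-A}\sum_{l\in\BB Z}e^{-A|l|}\Big)^{2^j}\le\frac12.
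\]
Summing over sequences, values of $k$ and frames shows that (c) fails with probability at most $CK^3e^{-Amt}$.

We can thus fix $C_1$ so that, for all $m,t\ge1$, conditions (a)--(c) hold with probability at least $1-e^{-2mt}$. Let $T$ be the least positive integer $t$ for which they hold. Then $\BB Ee^{mT}\le e^m(1+\sum_{t\ge1}e^{-mt})\le e^{2m}$. Set $c_0=1/(30C_1)$.

By (a), $\xi|\phi|\le\frac1{30}\sqrt{T/m}$ on $B_{20}(0)$. Since $N\ge K$, this proves the proposition when $T>m$. From now on assume $T\le m$. Then $\frac12\le e^{\xi\phi}\le2$ on $B_{20}(0)$, so every chain has weight at least $\frac12$.

\medskip\noindent
\emph{Step 3: from a chain to a graph.} Given a chain, choose a frame with $|a-x_0|\le1/K$ and $|a+\omega-x_N|\le6/K$. Let $\Pi$ be the polygonal curve through $a,x_0,\dots,x_N,a+\omega$, parametrized by arc length, and let $1+\ell$ be its length. In the coordinates of the frame, $\Pi$ runs from $0$ to $1$. For $x\in[0,1)$, let $\tau(x)$ be the first time at which its first coordinate equals $x$, and set $\tau(1)=1+\ell$. Let $f(x)$ be the second coordinate of $\Pi(\tau(x))$. Then $f(0)=f(1)=0$ and $|f|\le11$.

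We have $\tau(x')-\tau(x)\ge x'-x$ for $x'>x$. So the image of Lebesgue measure under $\tau$ is dominated by Lebesgue measure on $[0,1+\ell]$, and the difference has mass $\ell$. Using $e^{\xi\phi}\ge1+\xi\phi$ for the image and $e^{\xi\phi}\ge\frac12$ for the difference, we get
\begin{equation}\label{eqn-linear}
\int_\Pi e^{\xi\phi}|dz|\ge1+\xi S(f)+\ell/2.
\end{equation}

\medskip\noindent
\emph{Step 4: chaining.} Let $f_k$ be the piecewise affine interpolation of $f$ at the points of $2^{-k}\BB Z$. The graph of $f_m$ is inscribed in $\Pi$, so its length is at most $1+\ell$. Write $f_m'=u+u^*$, where $u=f_m'\mathbf 1_{\{|f_m'|\le1\}}$. Since $\sqrt{1+y^2}-1\ge\frac13\min\{y^2,|y|\}$, we have $\|u\|_{L^2}^2\le3\ell$ and $\|u^*\|_{L^1}\le3\ell$.

The function $f_k'$ is the conditional expectation of $f_m'$ given the dyadic intervals of length $2^{-k}$. Use orthogonality of martingale increments for $u$, and contraction in $L^1$ for $u^*$. This gives
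\begin{equation}\label{eqn-mart}
\sum_{k=1}^m\|f_k'-f_{k-1}'\|_{L^1}\le\sqrt{3m\ell}+6m\ell\le1+7m\ell.
\end{equation}

Define $g_k$ by rounding the values of $f$ on $2^{-k}\BB Z$ towards zero to multiples of $m^{-1}2^{-k}$, and interpolating. The sequence $g_0,\dots,g_m$ is admissible and $|g_k-f_k|\le m^{-1}2^{-k}$. Hence $|n_k(l)|\le3+m2^k|(f_k-f_{k-1})(l2^{-k})|$. Since $f_k-f_{k-1}$ vanishes on $2^{-k+1}\BB Z$, it follows that
\[
2^{-k}w_k\le4+m\|f_k'-f_{k-1}'\|_{L^1}.
\]
By~\eqref{eqn-mart}, $\sum_k2^{-k}w_k\le5m+7m^2\ell$. Summing (c) over $k$ therefore gives
\[
|S(g_m)-S(0)|\le C_1m^{-1/2}\Big(2\sum_k2^{-k}w_k+mT\Big)\le C_1\big(11\sqrt m\,T+14m^{3/2}\ell\big).
\]
On $[l/K,(l+1)/K]$ we have $|f-f_m|\le\tau((l+1)/K)-\tau(l/K)$. So $\|f-g_m\|_{L^1}\le(2+\ell)/K$. By (a) and $T\le m$,
\[
|S(f)-S(g_m)|\le C_1\sqrt{mT}\,(2+\ell)\le C_1(2\sqrt m\,T+m\ell).
\]
Adding (b), we obtain $|S(f)|\le15C_1(\sqrt m\,T+m^{3/2}\ell)$, and so $\xi|S(f)|\le\frac12(T/m+\ell)$. By~\eqref{eqn-linear},
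\[
\int_\Pi e^{\xi\phi}|dz|\ge1-\frac T{2m}.
\]

The first and last segments of $\Pi$ contribute at most $14/K\le14T/m$ to this integral. By (a), the oscillation of $\xi\phi$ on each $B_{1/K}(x_i)$ is at most $T/m$. So the chain has weight at least $1-16T/m$. Its weight is also at least $\frac12$, and $\max\{\frac12,1-y\}\ge e^{-2y}$ for $y\ge0$.
\end{proof}

\subsection{The lower bound for distances}

Let $\xi\le c_0$, $m=\lfloor(c_0/\xi)^{2/3}\rfloor$ and $K=2^m$. In this subsection put $r_j=K^{-j}/2$, and choose $J$ with $\ep\le r_J<K\ep$. For $z\in\BB S$, let $z_j\in r_j\BB Z^2$ be obtained by rounding both coordinates down. Let $T_j(z)$ be the variable of Proposition~\ref{prop-block} for the field $\phi_{r_{j+1},r_j}(z_j+r_j\,\cdot)$.

For fixed $z$ these variables are independent, so $\BB P[\sum_{j<J}T_j(z)>4J]\le e^{-2mJ}$. There are at most $9K^{2J}=9\cdot2^{2mJ}$ possible sequences $(z_0,\dots,z_{J-1})$. Hence with high probability
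\begin{equation}\label{eqn-all-z}
\sum_{j<J}T_j(z)\le4J,\qquad\forall z\in\BB S.
\end{equation}

View a crossing $P$ as a polygonal curve. A \emph{$j$-arc} is a subcurve which starts at some point $x$ and ends when it first reaches $\partial B_{r_j}(x)$. For a $j$-arc $\alpha$ with $j\le J$, put
\[
\mcl L(\alpha)=r_j^{-1}\int_\alpha e^{\xi\phi_{r_J,r_j}}|dz|,
\]
where $\phi_{r_J,r_J}=0$. Then $\mcl L(\alpha)\ge1$ if $j=J$.

If $j<J$, cut $\alpha$ from its starting point into as many consecutive $(j+1)$-arcs $\alpha_0,\dots,\alpha_{N-1}$ as possible. Their endpoints $x_0,\dots,x_N$ satisfy $r_j-r_{j+1}<|x_N-x_0|\le r_j$. For every $z\in\alpha$ we have $\alpha\subset B_{4r_j}(z_j)$, so the points $(x_i-z_j)/r_j$ form a chain. Proposition~\ref{prop-block} gives
\[
\mcl L(\alpha)\ge e^{-32T_j(z)/m}\min_i\mcl L(\alpha_i),\qquad\forall z\in\alpha.
\]
Start from a $0$-arc of $P$ and pass repeatedly to a minimizing subarc. Let $z$ be a point of the resulting $J$-arc. It belongs to all of the chosen arcs, so~\eqref{eqn-all-z} yields
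\[
\int_Pe^{\xi\phi_{r_J,1/2}}|dz|\ge\tfrac12e^{-128J/m}
\]
for all crossings $P$ simultaneously. Since $J\le\log\ep^{-1}/(m\log2)$, Lemma~\ref{lem-couple} shows that $D^{\xi,\ep}\ge\ep^{200/m^2}$ with high probability. Finally $m^{-2}\le4(\xi/c_0)^{4/3}$. This completes the proof of Theorem~\ref{thm-small}. \qed

\section{Proof of Theorem~\ref{thm-large}}\label{sec-large}

\subsection{Level lines}

A \emph{marked domain} is a bounded Jordan domain $V$ whose boundary is divided by two points into a \emph{moving arc} and a \emph{fixed arc}. We identify it conformally with $\BB H$ so that these arcs become $\BB R_-$ and $\BB R_+$, respectively. For $\rho_\pm>-2$, let $\eta$ be an SLE$_4(\rho_-;\rho_+)$ from $0$ to $\infty$ with force points $0^\pm$. It is a simple continuous curve, and it avoids $\BB R_\pm\setminus\{0\}$ if $\rho_\pm\ge0$.

Each interval of the fixed arc complementary to $\eta$ lies on the boundary of one component of $V\setminus\eta$. We call these components \emph{pockets}. A pocket is a Jordan domain bounded by a piece of the fixed arc and a piece of $\eta$. We use two known results.

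\medskip\noindent
\textbf{Level line coupling} (\cite{ss}, \cite{ig1}, \cite[Theorems 1.1.1--1.1.3]{ww}). Consider a GFF in $V$ with boundary values $u_-$ on the moving arc and $u_+$ on the fixed arc. Let $u$ be such that
\begin{equation}\label{eqn-rho}
\rho_-=\tfrac2\pi(u_--u)-2\quad\text{and}\quad\rho_+=\tfrac2\pi(u-u_+)
\end{equation}
both exceed $-2$. Then the field determines an SLE$_4(\rho_-;\rho_+)$ curve $\eta$, which we call its \emph{$u$-line}, with the following property. Given $\eta$ up to a stopping time, or all of $\eta$, the field is an independent GFF in each complementary component. Its boundary values are unchanged on $\partial V$, equal to $u$ on the side of $\eta$ facing the fixed arc, and equal to $u+\pi$ on the other side. The harmonic extension of these values to a point $z$ is a continuous martingale. Its quadratic variation is the decrease of the logarithm of the conformal radius at $z$.

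\medskip\noindent
\textbf{Moment formula} (\cite[Theorem 1.1]{ahs} with $\kappa=4$). In $\BB H$, let $\psi$ map the pocket with $1$ on its boundary conformally onto $\BB H$, fixing $1$ and sending the first and last points of its boundary traced by $\eta$ to $0$ and $\infty$. For $0\le s<(1+\rho_+/2)^2$,
\begin{equation}\label{eqn-ahs}
\BB E[\psi'(1)^s]=\frac{F(\sqrt s)}{F(0)},\qquad
F(x)=\prod_{\pm}\frac{\Gamma_1(1+\frac{\rho_+}2\pm x)}{\Gamma_1(2+\frac{\rho_-+\rho_+}2\pm x)}.
\end{equation}
The double gamma function $\Gamma_1$ is positive and continuous on $(0,\infty)$ and has a simple pole at $0$.

\medskip
Fix $\delta\in(0,1/10]$ and put
\[
s=(1-2\delta)^2\in(\tfrac12,1),\qquad q=2-\frac{2s}{1+\delta}\in(0,10\delta),\qquad\mu=\BB E[\psi'(1)^s].
\]
Note that $q+s>1$. We will use the \emph{main weights} $(\rho_-,\rho_+)=(4\delta-2,-2\delta)$. They correspond to $u_-=u_++\pi\delta$ and $u=u_+-\pi\delta$. For these weights~\eqref{eqn-ahs} gives
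\begin{equation}\label{eqn-mu}
\mu=\frac{\Gamma_1(\delta)\,\Gamma_1(2-3\delta)\,\Gamma_1(1+\delta)^2}{\Gamma_1(3\delta)\,\Gamma_1(2-\delta)\,\Gamma_1(1-\delta)^2}\le C,
\end{equation}
uniformly in $\delta$. We will also use two curves with $\rho_+>0$, for which we only need $\mu<\infty$. As before, $c$ and $C$ are universal. In particular they do not depend on $\delta$.

\subsection{The effect of one level line}

For $z\in V$, let $X(z)$ and $Y(z)=1-X(z)$ be the harmonic measures of the moving and fixed arcs, and let $r(z)=\dist(z,\partial V)$. The quantity we track is
\[
\Phi(V)=\int_Vr^{q-2}(XY)^s\,dz,
\]
where $dz$ is area measure. It is symmetric in the two arcs.

Let $\wt U$ be the union of the pockets and $\wt r(z)=\dist(z,\BB C\setminus\wt U)$. Let $\wt Y(z)$ be the probability that Brownian motion from $z$ leaves $V$ through the fixed arc without hitting $\eta$, and put $\wt X=1-\wt Y\ge X$. In each pocket, $\wt X$ and $\wt Y$ are the harmonic measures of its two arcs. By the Beurling estimate $\wt Y$ is continuous on $V$. It is non-negative, harmonic in $\wt U$ and zero elsewhere, so it is subharmonic on $V$.

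\begin{lem}\label{lem-moment}
For each $z\in V$ we have $\BB E[\wt X(z)^s]\le C\mu X(z)^s$.
\end{lem}
\begin{proof}
Work in $\BB H$ and put $b=\dist(1,\eta)\le1$. By Schwarz reflection, $\psi$ extends to a conformal map from a domain disjoint from $\eta$ onto $\BB C\setminus(-\infty,0]$. The latter has conformal radius $4$ at $1$, so Koebe's theorem gives $\psi'(1)\ge1/b$. In particular $\mu\ge1$, which settles the case $\arg z\ge\pi/4$.

Otherwise, by scale invariance, we may take $z=1+iy$ with $y\le1$. Then $X(z)\ge y/4$. Brownian motion must leave $B_b(1)$ in order to hit $\eta\cup\BB R_-$, so $\wt X(z)\le Cy/b\le C\psi'(1)X(z)$.
\end{proof}

Let $E_z$ be the event that $\dist(z,\eta)\le r(z)/10$, and let $B_z=B_{r(z)/20}(z)$. On $E_z$ the curve crosses the annulus around $z$ with radii $r(z)/10$ and $r(z)$. Brownian motion makes a loop around this annulus with probability bounded below, so
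\begin{equation}\label{eqn-on-E}
\wt X\ge c\quad\text{on }B_z\text{ whenever $E_z$ occurs}.
\end{equation}
Thus $\BB P[E_z]\le C\mu X(z)^s$. For the main weights we gain a factor of $\delta$.

\begin{lem}\label{lem-hit}
For the main weights, $\BB P[E_z]\le C\delta X(z)^s$.
\end{lem}
\begin{proof}
Let $X_t$ be the probability that Brownian motion from $z$ hits the moving arc or $\eta[0,t]$ no later than the fixed arc. This is continuous in $t$ and increases from $X(z)$ to $\wt X(z)$. Let $H_t+u_+$ be the harmonic extension to $z$ of the boundary values at time $t$. Then $H$ is a bounded continuous martingale with
\[
H_0=\pi\delta X_0,\qquad H_t\ge-\pi\delta X_t.
\]
The martingale $M_t=\int_0^tX^{s-1}\,dH$ is bounded in $L^2$. Integrating by parts and using $s>1/2$, we get
\[
M_t=X_t^{s-1}H_t-X_0^{s-1}H_0+(1-s)\int_0^tX^{s-2}H\,dX\ge-3\pi\delta X_t^s.
\]
Since $\BB EM_\infty=0$, Lemma~\ref{lem-moment} and~\eqref{eqn-mu} give $\BB E|M_\infty|\le6\pi\delta\,\BB E[\wt X(z)^s]\le C\delta X(z)^s$.

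On $E_z$, Koebe's theorem gives $\langle M\rangle_\infty\ge\langle H\rangle_\infty\ge\log(10/4)>\frac12$. Let $\tau$ be the first time that $|M|=1$. Then
\[
\BB P[E_z]\le\BB P[\tau<\infty]+2\BB E\langle M\rangle_\tau\le\BB E|M_\tau|+2\BB EM_\tau^2\le3\BB E|M_\infty|.\qedhere
\]
\end{proof}

\begin{prop}\label{prop-step}
There is a universal constant $\Lambda\ge1$ such that, for the main weights and every marked domain $V$,
\[
\BB E\sum_{\textup{pockets }V'}\Phi(V')\le\Lambda\,\Phi(V).
\]
If instead $\rho_+>0$, the same holds with a finite constant depending on $\delta$ and $\rho_\pm$.
\end{prop}
\begin{proof}
Fix $z\in V$ and put $I_z=\int_{B_z\cap\wt U}\wt r^{\,q-2}(\wt X\wt Y)^s$. Off $E_z$, Harnack's inequality and $\wt Y\le Y$ give
\begin{equation}\label{eqn-off}
I_z\le Cr(z)^q\wt X(z)^sY(z)^s.
\end{equation}

Now suppose that $E_z$ occurs. Mapping a pocket to $\BB H$ shows that $|\nabla\wt Y|$ equals $\frac2\pi\sin(\pi\wt Y)$ divided by the conformal radius. By Koebe's theorem and~\eqref{eqn-on-E}, $|\nabla\wt Y|\ge c\wt Y/\wt r$ on $B_z\cap\wt U$. On this set, therefore,
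\[
\Delta(\wt Y^{1+\delta})=\delta(1+\delta)\wt Y^{\delta-1}|\nabla\wt Y|^2\ge c\delta\,\wt Y^{1+\delta}\wt r^{\,-2}.
\]
The function $\wt Y^{1+\delta}$ is subharmonic on $V$, so its Laplacian is a positive measure there. Integrate this measure against a smooth $\chi\ge0$ which equals $1$ on $B_z$, is supported in $B_{r(z)/2}(z)$, and satisfies $\int|\Delta\chi|\le C$. Since $\wt Y\le Y\le3Y(z)$ on the support of $\chi$, we get
\[
\int_{B_z\cap\wt U}\wt Y^{1+\delta}\wt r^{\,-2}\le C\delta^{-1}Y(z)^{1+\delta}.
\]
We chose $q$ so that $s/(1+\delta)=1-q/2$. So H\"older's inequality gives, on $E_z$,
\begin{equation}\label{eqn-on}
I_z\le\big(C\delta^{-1}Y(z)^{1+\delta}\big)^{1-q/2}|B_z|^{q/2}\le C\delta^{-1}r(z)^qY(z)^s.
\end{equation}

For the main weights, \eqref{eqn-mu}, \eqref{eqn-off}, \eqref{eqn-on} and Lemmas~\ref{lem-moment} and~\ref{lem-hit} give
\[
\BB EI_z\le Cr(z)^q(X(z)Y(z))^s.
\]
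Integrate this against $r(z)^{-2}dz$. The claim follows because $\int_V\mathbf 1_{\{w\in B_z\}}r(z)^{-2}dz\ge c$ for every $w\in V$. When $\rho_+>0$, use $\BB P[E_z]\le C\mu X(z)^s$ in place of Lemma~\ref{lem-hit}.
\end{proof}

\subsection{Iterating the level lines}

Let $\mcl E$ be the open ellipse with axes $[-1,2]\times\{\frac12\}$ and $\{\frac12\}\times[\frac14,\frac34]$, marked at the ends of its long axis. Its boundary is smooth, so $XY$ is at most $Cr$ divided by the distance to the marked points. Since $q>0$ and $q+s>1$, it follows that $\Phi(\mcl E)<\infty$.

By the Markov property, $h|_{\mcl E}$ differs by a random harmonic function from a GFF $\wh h$ in $\mcl E$ with boundary values $\pi(1+\delta)$ on the upper arc and $-\pi$ on the lower arc. We first draw two curves in order to move away from $\partial\mcl E$.
\begin{itemize}
\item Draw the $0$-line of $-\wh h$, with the lower arc moving. By~\eqref{eqn-rho} its weights are $(0,2+2\delta)$.
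\item In the domain above it, draw the $\pi\delta$-line of $\wh h$, with the upper arc moving. Its weights are $(0,2\delta)$.
\end{itemize}
These curves meet each other and $\partial\mcl E$ only at the marked points. Let $V_0$ be the domain between them. There $\wh h$ has boundary value $\pi\delta$ on the upper arc, which we declare moving, and $0$ on the lower arc. Two applications of Proposition~\ref{prop-step} give $\BB E\Phi(V_0)<\infty$.

Starting from $\mcl V_0=\{V_0\}$, we define countable families $\mcl V_k$ of marked domains. Let $\mcl F_k$ be generated by the curves used to construct $\mcl V_k$. Inductively, given $\mcl F_k$, the field $\wh h$ is an independent GFF in each $V\in\mcl V_k$, with boundary values $(1-k)\pi\delta$ on the moving arc and $-k\pi\delta$ on the fixed arc. In each such $V$ draw the $u$-line with $u=-(k+1)\pi\delta$. It has the main weights. Let $\mcl V_{k+1}$ consist of all the resulting pockets. In each pocket, declare the new arc fixed and the old arc moving. This continues the induction, and Proposition~\ref{prop-step} gives
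\begin{equation}\label{eqn-growth}
\BB E\sum_{V\in\mcl V_k}\Phi(V)\le\Lambda^k\,\BB E\Phi(V_0).
\end{equation}

Let $U_k$ be the union of the domains in $\mcl V_k$ and $r_k(z)=\dist(z,\BB C\setminus U_k)$. On $U_k$, write $X_k,Y_k,\wt X_k,\wt Y_k$ for the functions of the preceding subsection. Let $A\ge12$ be a universal constant, to be fixed in the next proof. Call $w\in\BB S^\ep$ \emph{$k$-good} if
\[
10\ep\le r_k(w)\le A\ep,\qquad X_k(w)\le\tfrac34,\qquad\wt X_k(w)\ge\tfrac14.
\]
Call $w$ \emph{good} if it is $k$-good for some $k\ge0$.

\begin{lem}\label{lem-cross}
With high probability there is a crossing all of whose vertices are good.
\end{lem}
\begin{proof}
On the strip $\{-1<\operatorname{Re}z<2\}$, let $f_0$ be the continuous function which equals $X_0$ in $V_0$, $1$ above $V_0$, and $0$ below $V_0$. Put $f_{k+1}=f_k$ off $U_k$. On $U_k$, put $f_{k+1}=\wt X_k$ if $k$ is even and $f_{k+1}=\wt Y_k$ if $k$ is odd. The two arcs exchange roles at each step. So on $U_k$ we have $f_k=X_k$ for even $k$ and $f_k=Y_k$ for odd $k$. The last two conditions in the definition of $k$-good thus say that the closed interval with endpoints $f_k(w)$ and $f_{k+1}(w)$ meets $[\frac14,\frac34]$.

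For $z\in\BB S^\ep$, let $n(z)$ be the first $k$ with $r_k(z)<10\ep$. On $\{n(z)>k\}$ we have $\BB E[\wh h_\ep(z)\mid\mcl F_k]\le(1-k)\pi\delta$. By Markov's inequality, $n(z)$ is a.s.\ finite. Color $z$ red if $f_{n(z)}(z)\ge\frac12$, and blue otherwise. For small $\ep$ the top row is red and the bottom row is blue.

We claim that with high probability, whenever $z$ and $w$ have different colors and $|z-w|\le\sqrt2\ep$, one of them is good. Given this, every path from the top row to the bottom row, with diagonal steps allowed, contains a good vertex. The lemma then follows from planar duality for site percolation.

Below we use that a non-negative harmonic function on $B_{10\ep}(w)$ has values at $z$ and $w$ within a factor of $2$ of each other. There are three cases.

\emph{Case 1: $n(z)=n(w)=0$.} The two points are then within $12\ep$ of a common point at which $f_0\in\{0,1\}$. Since $f_0$ is uniformly continuous near $\BB S$, with high probability no such pair has different colors.

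\emph{Case 2: $n(z)=n(w)=k+1$ with $k\ge0$.} The two points lie in the same domain of $\mcl V_k$. After exchanging them if necessary, $\wt X_k(w)\ge\frac12$ and $\wt Y_k(z)\ge\frac12$. Then $Y_k(w)\ge\frac12Y_k(z)\ge\frac14$. The point $z$ lies in a pocket and $r_{k+1}(z)<10\ep\le r_k(z)$, so the new level line comes within $10\ep$ of $z$. The Beurling estimate gives $\frac12\le\wt Y_k(z)\le C(\ep/r_k(z))^{1/2}$. Hence $r_k(w)\le A\ep$ for a universal $A$, and $w$ is $k$-good.

\emph{Case 3: $n(z)\ne n(w)$, say $j=n(z)<n(w)$.} Then $10\ep\le r_k(w)\le12\ep$ for $j\le k<n(w)$. Suppose that $z$ is red; otherwise replace each $f_k$ by $1-f_k$. We have $f_j(w)\ge\frac12f_j(z)\ge\frac14$ and $f_{n(w)}(w)\le\frac12$. Let $k\ge j$ be the first index with $f_{k+1}(w)\le\frac12$. Then $k<n(w)$ and $f_k(w)\ge\frac14$, so $w$ is $k$-good.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-large}]
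Since $\lambda\ge-1/2$~\cite[Lemma 1.1]{gp}, we may assume that $\xi$ is large. Take
\[
\delta=\frac{2\log(2\Lambda)}{\pi\xi}\le\frac1{10}.
\]
Let $N_k$ be the number of $k$-good vertices, and let $G_k(w)$ be the event $\{10\ep\le r_k(w)\le A\ep\}$. By Lemma~\ref{lem-moment}, \eqref{eqn-mu} and Markov's inequality, followed by Harnack's inequality,
\[
\BB P[w\text{ is $k$-good}\mid\mcl F_k]\le C\,\mathbf 1_{G_k(w)}(X_kY_k)^s(w)\le C\ep^{-q}\int_{B_{\ep/2}(w)\cap U_k}r_k^{q-2}(X_kY_k)^s.
\]
Summing over $w$ and using~\eqref{eqn-growth}, we get
\begin{equation}\label{eqn-count}
\BB EN_k\le C\ep^{-q}\Lambda^k\,\BB E\Phi(V_0).
\end{equation}

On $G_k(w)$, the conditional law of $\wh h_\ep(w)$ given $\mcl F_k$ is Gaussian with mean at most $(1-k)\pi\delta$ and variance at most $\log(4A)$. Take a union bound over $w\in\BB S^\ep$ and $k\ge0$. With high probability, for all $k$ and all $k$-good $w$,
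\[
\wh h_\ep(w)\le-k\pi\delta/2+(\log\ep^{-1})^{2/3}.
\]
All good vertices lie in $\ol V_0\cap\BB S$, which is a compact subset of $\mcl E$. On this set the harmonic function $h-\wh h$ is bounded by an a.s.\ finite random variable which does not depend on $\ep$.

Our choice of $\delta$ gives $e^{-\xi\pi\delta/2}=1/(2\Lambda)$. So by Lemma~\ref{lem-cross}, with high probability
\[
D^{\xi,\ep}\le\sum_{w\text{ good}}\ep\,e^{\xi h_\ep(w)}\le\ep^{1-o(1)}\sum_{k\ge0}(2\Lambda)^{-k}N_k.
\]
By~\eqref{eqn-count}, the last sum has expectation $O(\ep^{-q})$ for fixed $\xi$. Markov's inequality gives $\lambda(\xi)\ge1-q\ge1-10\delta=1-C/\xi$. The limit follows since $\lambda\le1$~\cite[Lemma 1.1]{gp}.
\end{proof}

\section{Consequences for the central charge}\label{sec-cc}

As in~\cite[Section 4]{gp}, associate with LFPP the background charge $Q(\xi)=(1-\lambda(\xi))/\xi$ and the central charge $\mathbf c(\xi)=25-6Q(\xi)^2$. For $\xi=\gamma/d_\gamma$ one has $Q=2/\gamma+\gamma/2$.

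\begin{cor}
As $\xi\to0$ we have $\xi^{-1}-Q(\xi)\asymp\xi^{1/3}$. As $\mathbf c\to-\infty$, the dimension of LQG with central charge $\mathbf c$ satisfies $d_\gamma-2\asymp|\mathbf c|^{-2/3}$. For all $\xi>0$,
\[
Q(\xi)\le C\xi^{-2}\quad\text{and}\quad25-\mathbf c(\xi)\le C\xi^{-4}.
\]
\end{cor}
\begin{proof}
The first statement is Theorem~\ref{thm-small}. The second follows from Corollary~\ref{cor-d}, since $|\mathbf c|\sim24/\gamma^2$ as $\gamma\to0$. The last two follow from Theorem~\ref{thm-large} and $Q\ge0$.
\end{proof}

For comparison, Watabiki's formula would make $d_\gamma-2$ of order $|\mathbf c|^{-1}$, and~\eqref{eqn-dg} would make it of order $|\mathbf c|^{-1/2}$.

\begin{remark}
Two questions are left open. The first is whether $\lambda(\xi)/\xi^{4/3}$ converges as $\xi\to0$. The second is the true decay rate of $Q(\xi)$ as $\xi\to\infty$, which now lies between the lower bound $c\,\xi^{-1}e^{-C\xi}$ of~\cite{dgs} and our upper bound $C\xi^{-2}$.
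\end{remark}

\end{document}
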